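\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\F}{\mathcal F}
\newcommand{\C}{\mathcal C}
\newcommand{\eps}{\epsilon}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\pf}{\noindent{\sc Proof: }}
\newcommand{\Cox}{\hfill$\Box$\medskip}
\begin{document}

\begin{center}
{\large\bf The Outer Boundary of a Random Walk That Can Jump Has Dimension 2.}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\bf Abstract}
The {\em outer boundary} of a planar lattice walk consists of the visited sites that can be approached from infinity through unvisited ones. After $n$ steps of simple random walk it has about $n^{2/3}$ points, in agreement with Mandelbrot's value $4/3$ for the dimension of the Brownian frontier. We show that this law is not universal. If a centered walk of finite variance can jump over a site, however rarely, then its outer boundary has $n^{1-o(1)}$ points and converges to the entire Brownian path. The proof uses first passage sets of the Gaussian free field to cut the Brownian path into small pieces at finitely many points.

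\section{Introduction}

Let $R$ be a finite subset of $\Z^2$. Exactly one nearest-neighbor component of its complement is infinite, and the points of $R$ having a neighbor in that component form the {\em outer boundary} $\partial R$. Our concern is the range $R=S[0,n]$ of a random walk. The continuous counterpart of $\partial S[0,n]$ is the frontier of planar Brownian motion, for which Mandelbrot (1982) predicted dimension $4/3$. Bishop, Jones, Pemantle and Peres (1997) showed that the dimension exceeds 1, and drew a consequence for the outer boundary of simple random walk. Lawler (1996) expressed the dimension through a disconnection exponent, and Lawler, Schramm and Werner (2001) proved Mandelbrot's conjecture. Together with Lawler and Puckette (1997, 2000), this gives for simple random walk
\[
\E|\partial S[0,n]|=n^{2/3+o(1)},\qquad \PP(0\in\partial S[0,n])=n^{-1/8+o(1)} .
\]
One would expect the same of any walk that converges to Brownian motion. Indeed, Cranston and Mountford (1991) proved that the intersection exponent is the same for all centered walks of finite variance. Our main result is that the outer boundary is not universal in this way.

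Call two sites {\em adjacent} if they differ by at most 1 in each coordinate, and call the components of a set under this relation its {\em clusters}.

\begin{thm}\label{main}
Let $S$ be a random walk on $\Z^2$ whose steps have mean zero and a finite, nonsingular covariance matrix. Suppose that a step lies outside $\{-1,0,1\}^2$ with positive probability. Then as $n\to\infty$:
\begin{enumerate}
\item[(i)] $\log|\partial S[0,n]|/\log n\to1$ in probability;
\item[(ii)] the largest diameter of a cluster of $S[0,n]$ is $o(\sqrt n)$ in probability;
\item[(iii)] $n^{-1/2}\partial S[0,n]$ converges in law, in the Hausdorff metric, to the whole range $B[0,1]$ of the limiting Brownian motion;
\item[(iv)] $\PP(0\in\partial S[0,n])=n^{-o(1)}$.
\end{enumerate}
\end{thm}

\noindent{\em Remarks:} The theorem applies to a randomly moving chess knight, and to a simple random walk that doubles one step in a million. The hypothesis cannot be weakened in (ii), since otherwise the range is a single cluster. Because $B[0,1]$ has area zero, (ii) also shows that the walk encloses only $o(n)$ sites. The closest precedent we know is numerical: Grossman and Aharony (1987) observed that the dimension of the perimeter of a percolation cluster depends on the rule used to approach it. Desbois and Ouvry (2008) simulated related variants of the frontier for closed walks.

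A long step helps only at a place where no other part of the walk closes the opening. Most of the Brownian path is crossed by many other strands, so it is not clear that such places can give access to its interior. The following statement shows that they do. {\em Necks} are a special kind of local cut time, defined in the next section.

\begin{thm}\label{cuts}
Let $B$ be a two-sided planar Brownian motion. With probability 1, for every $\eps>0$, the set $B[0,1]$ is covered by the interiors of finitely many Jordan curves of diameter less than $\eps$, each of which meets $B[0,1]$ in finitely many points. Each of these points is visited only once during $[0,1]$, and the time of the visit is a neck.
\end{thm}

\noindent{\sc Remark:} Werner asked whether one can travel between any two complementary components of $B[0,1]$ while meeting the path finitely often; see the open problems in M\"orters and Peres (2010), and Gwynne and Pfeffer (2020) for the analogous question about SLE. Theorem \ref{cuts} implies this. For our purpose the nature of the crossing points is essential, since the walk must have openings next to them.

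Here is why a free field enters. We model a region crossed by many strands by a Poisson cloud of Brownian excursions of intensity $b^2$, and show by induction on $b$ that the cloud can be circled close to the boundary. Adding an independent loop soup turns the cloud into a Gaussian free field, for which $b$ is merely an additive constant. This lets us compare $b+\delta$ with $b$ at a cost that does not depend on $b$. To pay that cost we need obstacles made by the cloud to be much rarer than connections in the field. They are, because the loops can prolong an obstacle from whatever scale it stops at.

Section 2 defines necks and shows that the walk has an opening near each of them. Section 3 collects what we need about the free field. Section 4 reduces Theorem \ref{cuts} to one estimate on the cloud, which is proved in Section 5. Theorem \ref{main} is deduced in Section 6, and Section 7 contains some comments.

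\section{Necks and gaps}

\noindent{\bf Notation:} We apply a linear map that makes the covariance the identity, and regard the plane as $\mathbb C$; adjacency still refers to the original lattice. The walk is run in both directions of time and interpolated linearly. By Donsker's theorem we may couple the rescaled walks $S(n\,\cdot)/\sqrt n$ so that they converge to $B$ locally uniformly. The letters $c,C$ denote positive constants whose values may change.

\medskip
\noindent{\bf Definitions:} Let $\omega$ be a path on $[s,s']$, let $J=[a,a+\ell]\subset[s,s']$, and let $w\neq0$. Say that $\omega$ is {\bf straight} on $J$ with velocity $w$ if for some $z$,
\[
|\omega(a+u\ell)-z-uw\sqrt\ell\,|<10^{-6}|w|\sqrt\ell\qquad(0\le u\le1).
\]
Call $J$ a {\bf passage} if in addition both
\[
\dist\big(\omega[s,a],\,\omega[a+\ell/5,s']\big)\quad\mbox{and}\quad
\dist\big(\omega[s,a+4\ell/5],\,\omega[a+\ell,s']\big)
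\]
exceed $|w|\sqrt\ell/8$. A {\bf loose passage} is defined in the same way with $10^{-5}$ and $1/10$ in place of $10^{-6}$ and $1/8$.

A time $t$ is a {\bf standard neck} if it lies in the middle third of arbitrarily short passages with $|w|=1$. The parts of $\omega$ before and after $t$ then meet only at $\omega(t)$, and this point is visited once. A time is a {\bf neck} if near it the path is the image, under a conformal map and the Brownian change of clock, of a path with a standard neck at the corresponding time. Necks are preserved by conformal maps and by time reversal. Since conformal maps are locally almost similarities, a neck lies in arbitrarily short loose passages with $|w|=1$, relative to a small fixed interval $[s,s']$.

For the walk, $k$ is a {\bf gap} of the time interval $[a,b]$ if no site visited during $[a,k]$ is equal or adjacent to a site visited during $[k+1,b]$.

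\begin{lem}\label{exist}
(a) With positive probability, $B$ is straight on $[0,1]$ with velocity 1 and has a standard neck, relative to $[0,1]$, in the middle third.

(b) Fix $w\ne0$. Let $p(n)$ be the probability that $S$ is straight on $[0,n]$ with velocity $w$ and that $[0,n]$ has a gap in its middle third. Then $\liminf p(n)>0$.
\end{lem}

\pf As in Burdzy's (1989) construction of cut points, we perturb the borderline case of points of increase. Divide space by $w$, so that the velocity is 1. For a path on $[0,M]$ and an integer $i\in[0.4M,0.6M]$, put $X(u)=\omega(i-u)-\omega(i)$ and $Y(u)=\omega(i+1+u)-\omega(i+1)$. Let $E_i$ be the event that $|X(u)+u/\sqrt M|$ and $|Y(u)-u/\sqrt M|$ stay below $10^{-7}\sqrt M$, and that for some power of two $\rho\in[10,M^{1/4}]$:
\begin{quote}
1. $X$ stays in $\{\re z<1/100,\ |\im z|<\rho\}\cup\{\re z<-5\rho\}$;

2. $Y$ avoids $\{\re z\le-1/100,\ |\im z|\le2\rho\}\cup\{\re z\le-3\rho\}$, but visits $\{\re z<-2\rho\}$.
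\end{quote}
This is an open condition on the increments outside $[i,i+1]$. If $M$ is large, $E_i$ holds and $\omega$ is straight on $[i,i+1]$, then $\omega$ is straight on $[0,M]$ and $[i,i+1]$ is a passage.

For Brownian motion and fixed $\rho$, each of $X$ and $Y$ behaves as required with probability at least $c/\sqrt M$. Indeed, by the gambler's ruin estimate and the support theorem, it costs $c/\rho$ to reach distance $\rho$ on the correct side, and a constant to make the moves at scale $\rho$. It then costs $c\rho/\sqrt M$ to reach a small multiple of $\sqrt M$ without coming back, and a constant to follow the line. Different $\rho$ give disjoint events, because they confine $\min\re Y$ to disjoint intervals. Hence $\sum_i\PP(E_i)\ge c\log M$. Fix $M$ so that this sum is at least 3.

To prove (b), let $m=\lfloor n/M\rfloor$ and consider the intervals $J_i=[im,(i+1)m]$. For large $n$, the events $E_i$ for the rescaled walk have total probability at least 2. Let $Z_i$ be the event defining $p(m)$ for $J_i$, thinned by an independent coin so that its probability is $q=\min(p(m),M^{-2})$. The $Z_i$ are independent, and $Z_i$ is independent of $E_i$. On $E_i\cap Z_i$ the interval $J_i$ is a passage, so its gap is a gap of $[0,n]$. By inclusion-exclusion,
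\begin{equation}\label{rec}
p(n)\ge 2q-M^2q^2\ge\min\big(p(\lfloor n/M\rfloor),M^{-2}\big).
\end{equation}
It remains to check that $p(n)>0$ for all large $n$. Let $\xi$ be a possible step outside $\{-1,0,1\}^2$. Choose a simple arc that follows the required line well within the tolerance, and that contains a short segment $\theta\xi$ at its middle. Let the walk trace this segment with $\lfloor\theta\sqrt n\rfloor$ steps equal to $\xi$, and follow the two remaining parts of the arc closely. This has positive probability by Donsker's theorem, and the middle step of the segment is a gap.

For (a), let $p_k$ be the probability that there is a nested chain of $k$ intervals in $[0,1]$, each satisfying its event $E_i$ relative to the previous one, with $B$ straight on the last. The same computation gives $p_{k+1}\ge\min(p_k,M^{-2})$. These events decrease, so by K\"onig's lemma there is an infinite chain with positive probability. Each of its intervals is a passage for the previous one and lies in the middle third of it. Hence each is a passage for $[0,1]$, and their intersection is a standard neck. \Cox

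\begin{lem}\label{stable}
Fix $s<s'$ and an open interval $W\subset(s,s')$. Let $E$ be the event that $W$ contains arbitrarily short loose passages of $B|_{[s,s']}$ with $|w|=1$. Let $H_n$ be the event that $[sn,s'n]$ has no gap in $nW$. Then $\PP(E\cap H_n)\to0$.
\end{lem}

\pf We use rescaled time and space for the walk. Call a dyadic interval $D$ of length $\delta$ {\em marked} if some loose passage $J\subset W$ with $|w|=1$ has length $\ell\in[100\delta,200\delta)$ and midpoint in $D$. Put $D'=D+2\delta$. The corresponding velocity on $D$ is $w\sqrt{\delta/\ell}$. Round it to a point $w'$ of a fixed finite $10^{-7}$-net.

Suppose $D$ is marked and $H_n$ holds. Replace the increments on each of $D$ and $D'$ by any that are straight with velocity $w'$ and have a gap in the middle third. No position moves by more than $10^{-4}\sqrt\ell$. Two times in $J$ that differ by at least $\delta/3\ge\ell/600$ therefore still give distant sites. With the passage inequalities, this shows that both new gaps are gaps of the whole interval.

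No gap is created outside $J=[a,a+\ell]$. To see this, consider a pair of times on opposite sides of a time before $a$. If the later one is at most $a+\ell/5$, neither site has moved. Otherwise the two sites were far apart before the change. The argument after $J$ is symmetric. So the new path lies in the event $F_D$ that the set of gaps in $W$ has diameter at least $\delta$ and lies within distance $200\delta$ of $D$.

The increments on $D$, on $D'$ and elsewhere are independent. Choosing the most likely $w'$ and using Lemma \ref{exist}(b), we get for large $n$
\[
\PP(F_D)\ge c\,\PP(D\mbox{ is marked},\,H_n),
\]
with $c$ independent of $D$. A path belongs to $F_D$ for only a bounded number of $D$. Thus for any finite family of dyadic intervals, and large $n$, the probability that $H_n$ holds and at least $m$ members are marked is at most $C/m$. On $E$, infinitely many intervals are marked for $B$, and each of them is marked for the walk when $n$ is large. Now let $n$, the family and $m$ grow, in that order. \Cox

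\section{Clouds of excursions and first passage sets}

\noindent{\bf Definitions:} Consider a locally finite family of paths in a domain. An arc or Jordan curve in the domain is {\bf passable} if only finitely many of its points are visited, each exactly once and at a neck. This notion is conformally invariant. It is preserved when paths are deleted, or are replaced by disjoint subpaths whose endpoints are off the curve. Events asserting the existence of passable curves are analytic, hence measurable after completion.

Let $\nu$ be the Brownian excursion measure of a simply connected domain, normalized so that Property 1 below holds. Given a piecewise constant $f\ge0$ on the boundary, a {\bf cloud with profile} $f$ is a Poisson process with intensity $f(\gamma_-)f(\gamma_+)\,\nu(d\gamma)$, where $\gamma_\pm$ are the endpoints of $\gamma$. Clouds are conformally invariant. We couple all of them so that they increase with the profile.

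Say that $b>0$ is {\bf permeable} if, for the cloud with constant profile $b$ in the disk $\D$, almost surely every compact subset of $\D$ is surrounded by a passable Jordan curve. Our aim is to show that every $b$ is permeable.

\medskip
Clouds are also defined on the metric graph obtained from $N^{-1}\Z^2\cap\D$ by replacing edges with segments. Estimates for this graph are always meant in the limit $N\to\infty$, and we describe regions in half-plane coordinates when convenient. Given a level $h>0$ and a collection of loops and excursions, a path in the graph is {\bf high} if their total local time exceeds $h^2/2$ along it. The existence of a high path is an increasing event, so the FKG inequality for Poisson processes applies. We use the following known facts.

\begin{enumerate}
\item The loop soup of intensity $1/2$ and an independent cloud with profile $f$ have total local time $\varphi^2/2$, where $\varphi$ is the Gaussian free field on the metric graph with boundary values $f$. As $N\to\infty$, the excursions that meet a given compact subset of the domain converge in law to those of the Brownian cloud. (Le Jan (2011), Lupu (2016); in this form, Aru, Lupu and Sep\'ulveda (2020b).)

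\item Suppose that $f\ge h$, with equality outside two disjoint closed arcs $I$ and $I'$. A high path joins $I$ to $I'$ with probability $1-e^{-2m}$, where $m$ is the expected number of excursions between them for the profile $f-h$ (Lupu and Werner (2018)). In half-plane coordinates, $m$ tends to a constant multiple of
\[
\int_I\int_{I'}(f(x)-h)(f(y)-h)(x-y)^{-2}\,dy\,dx .
\]

\item If $f\ge h$, the {\bf first passage set} at level $h$ is the closed union of the boundary and the high paths issuing from it. It converges in law, in the Hausdorff metric, to a connected set $A$. This set has the law of the closed union of $\partial\D$ and the clusters containing an excursion, in a Brownian loop soup of central charge 1 together with a cloud of profile $f-h$ (Aru, Lupu and Sep\'ulveda (2020b)). We call the components of $\D\setminus A$ its {\bf holes}. A fixed point of $\D$ lies in a hole almost surely.

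\item Write $A_\delta$ for $A$ when $f-h\equiv\delta$. These sets are M\"obius invariant in law, increase with $\delta$, and shrink to $\partial\D$ as $\delta\downarrow0$. With probability $1-O(\delta)$, the hole containing 0 is a Jordan domain whose boundary touches $\partial\D$. (With this probability it is bounded by a loop of the smallest two-valued set with lower level $-\delta$; see Aru, Lupu and Sep\'ulveda (2020a) and Section 3 of Aru and Sep\'ulveda (2018).)
\end{enumerate}

\begin{lem}\label{markov}
Let $f\ge h>0$. Let $K$ be a Brownian cloud with profile at most $f$, coupled as the limit of the corresponding part of the lattice cloud with profile $f$. Let $(K,A)$ be a subsequential limit in law of $K$ and the first passage set at level $h$, and let $O$ be the hole containing a given point. There is a family $\Xi$ which, given $A$, is a cloud with profile $h$ in $O$, such that the pieces of $K$ in $O$ are disjoint pieces of $\Xi$. In particular, if $h$ is permeable, every compact subset of $O$ is surrounded by a Jordan curve in $O$ that is passable for $K$.
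\end{lem}

\pf On the metric graph, given the first passage set, the excursions away from it made by the loops and the cloud together form a cloud with profile $h$. This is a form of the spatial Markov property of Werner (2016) and A\"\i d\'ekon (2020), and we recall the computation.

Let $F$ be a fixed finite union of closed segments containing the boundary, and let $\nu_F$ be the excursion measure away from $F$. Let $g$ take values in $[0,1]$ and equal 1 on small excursions. Weighting each excursion $\gamma$ away from $F$ by $g(\gamma)$ lowers the conductances of the network induced on $F$ and adds killing. The Laplace transforms behind Property 1, for the original and the weighted network, give for $V\ge0$
\[
\E\Big[e^{-\int_FV\varphi^2}\prod_\gamma g(\gamma)\Big]
=\E\exp\Big(-\int_FV\varphi^2-\int(1-g(\gamma))\,\varphi(\gamma_-)\varphi(\gamma_+)\,\nu_F(d\gamma)\Big).
\]
Now condition on $\varphi^2|_F$. If every endpoint of $F$ is joined to the boundary within $F\cap\{\varphi\ne0\}$, then $\varphi>0$ at these endpoints, and the identity says that the excursions form a cloud with profile $|\varphi|$. Apply this to dyadic outer approximations of the first passage set. The event that an approximation equals $F$ is determined by $\varphi^2|_F$, and the values at its endpoints tend to $h$. This proves the lattice statement.

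Hausdorff convergence of connected sets gives Carath\'eodory convergence of the lattice holes to $O$. By the Beurling estimate, the Poisson excursions in these holes that meet a given compact subset of $O$ converge to those of a Brownian cloud in $O$. The lattice excursions contain the pieces of the lattice version of $K$, and this passes to the limit. \Cox

\begin{lem}\label{arch}
Let $0<h\le b_1$. The following hold, with constants depending only on $b_1$ and the conformal geometry.

(a) With probability at least $c$, the loop soup alone contains a high circuit around a given topological annulus in $\D$.

(b) Let $\alpha$ be a cross-cut with both ends in the interior of a boundary arc $I'$. With probability at least $c$, the loop soup and a cloud with profile $\frac32b_1\mathbf 1_{I'}$ contain a high path from $I'$ to $I'$ that follows $\alpha$ within a given neighborhood.

(c) Let $I$ be an arc disjoint from $I'$, and suppose the profile is at most $4b_1$ on $I\cup I'$ and at most $h$ elsewhere. Let $Z$ be a closed set that is separated from $I$ by $\alpha$ and disjoint from $\alpha$. Then a high path joins $I$ to $Z$ with probability at most $C\int_I\int_{I'}(x-y)^{-2}\,dy\,dx$.
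\end{lem}

\pf Let $g$ vanish on the boundary and have Dirichlet energy $\mathcal E(g)$, and let $p_g$ be the probability of some event for $\varphi+g$. The Cameron--Martin formula and the Cauchy--Schwarz inequality give
\begin{equation}\label{cm}
p_0^2\le e^{\mathcal E(g)}\,p_g\,p_{-g}.
\end{equation}
For (a), a single loop goes around the annulus with probability at least $c$, and then $\varphi>0$ along it with conditional probability $1/2$. Apply (\ref{cm}) with $g=h$ on the annulus.

For (b), with probability at least $c$ an excursion of the cloud with profile $(\frac32b_1-h)\mathbf 1_{I'}$ follows $\alpha$, and the corresponding field is positive along it. Raising the profile to $\frac32b_1\mathbf 1_{I'}$ adds $hu$ to the field, where $u$ is the harmonic measure of $I'$. Apply (\ref{cm}) with $g=h(1-u)$ near $\alpha$; this function vanishes on $I'$.

For (c), raise the profile to $4b_1$ on $I\cup I'$ and to $h$ elsewhere. A high path from $I$ to $Z$ and the path in (b) together join $I$ to $I'$. Now use the FKG inequality and Property 2. \Cox

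\begin{lem}\label{thin}
Fix $\eps>0$, and let $O$ be the hole of $A_\delta$ containing 0. With probability tending to 1 as $\delta\to0$, it is a Jordan domain, $\partial O$ meets every arc of $\partial\D$ of length $\eps$, and the normalized Riemann map $\Phi:\D\to O$ satisfies $|\Phi(z)-z|<\eps$ on $\overline\D$.
\end{lem}

\pf Fix a boundary arc $I$ and $\eps'>0$. For small $\delta_0$, with probability at least $1-\eps'$, the hole of $A_{\delta_0}$ containing 0 contains an arc from 0 to $\partial\D$. By rotation invariance, it is unlikely that all such arcs end in a given tiny part of the circle. So by M\"obius invariance, if $z$ is close enough to the midpoint of $I$, then with probability at least $1-2\eps'$ some arc joins $z$ to $I$ in $\D\setminus A_{\delta_0}$. When $\delta$ is small, $z\in O$ with high probability, and then $O$ contains this arc.

Do this for all $I$ in a fine partition of the circle. With high probability, $O$ contains a disk of radius nearly 1, together with arcs that divide the remaining collar into cells of small diameter. The Jordan curve $\partial O$ passes through the endpoints of these arcs in order, and stays in the closed cells between them. It is thus uniformly close to $\partial\D$ as a parametrized curve. Rad\'o's theorem (Pommerenke (1992), Theorem 2.11) finishes the proof. \Cox

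\section{A criterion for permeability}

We now work in the strip $\R\times(0,\pi)$. The rectangle $Q(s,t)=(s,t)\times(0,\pi)$ is {\bf blocked} if, for some $\eta>0$, no passable arc in it joins $\{\im z<\eta\}$ to $\{\im z>\pi-\eta\}$. If it is blocked, so is every shorter rectangle $Q(s',t')$ inside it. Let $q_b(t)$ be the probability that the cloud with profile $b$ blocks $Q(0,t)$, with $q_b(t)=1$ for $t\le0$, and put
\[
a_b(t)=e^tq_b(t).
\]

Fix $b_1\ge1$ and assume $b\le b_1+1$. For $j\in\Z$, {\bf slab} $j$ is $Q(j,j+1)$. It is {\bf crowded} if it is crossed more than $k$ times, where $k$ is chosen below. A {\bf strand} is a Brownian motion started at $1+i\pi/2$, killed on the boundary, and conditioned to reach $\{\re z=0\}$. Let $\PP^*$ be the law of the family made of $k$ independent strands and those excursions of the cloud that stay in $\{\re z<1\}$. An event is {\em increasing} if it is preserved by adding or prolonging paths.

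Cut all paths at their visits to the line $\{\re z=j+1\}$, and call a piece {\em deep} if it touches both this line and $\{\re z=j\}$. Let $\F_j$ record everything except the excursions lying entirely to the left of $\{\re z=j+1\}$ and the deep pieces. Of each deep piece it records only the endpoints on that line. It determines whether slab $j$ is crowded, and all that happens to its right.

\begin{lem}\label{decouple}
One can choose $k=k(b_1)$ so that the following hold. In (b) and (c), $G$ is any increasing event determined by the paths in $\{\re z<0\}$.

(a) Under $\PP$ and $\PP^*$, any $n$ given consecutive slabs in $\{\re z\le0\}$ are all crowded with probability at most $Ce^{-3n}$.

(b) Let $j<0$. Under $\PP$ and $\PP^*$, the translate of $G$ by $j$ has conditional probability at most $C\,\PP^*(G)$ given $\F_j$, on the event that slab $j$ is not crowded.

(c) If $b\ge b_0>0$, then $\PP^*(G)\le C(b_0)\,\PP(G)$.
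\end{lem}

\pf From a line $\{\re z=j\}$, Brownian motion has probability bounded below of dying before it reaches a neighboring line. So the number of crossings that a path makes after its first has an exponential tail. The excursions that cross one of the $n$ slabs have $\nu$-mass at most $Cn$. Hence the total number $N$ of crossings satisfies $\E e^{\theta N}\le C^ke^{Cn}$ for some $\theta>0$, and (a) follows when $k$ is large.

Given $\F_j$, the excursions to the left of $\{\re z=j+1\}$ are still Poisson, and the deep pieces, at most $k$ in number, are independent Brownian excursions. Reverse time where needed so that each starts on that line. Consider the part of a deep piece from its first to its last visit to $\{\re z\le j\}$. By the boundary Harnack principle in the slab, its law is at most $C$ times that of the corresponding part of the first deep piece of a translated strand, whatever the endpoints. Since $G$ is increasing, (b) follows.

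The excursions that meet $\{\re z=1\}$ are independent of those that stay to its left. With probability at least $c(b_0)$, at least $k$ of them go from this line to $\{\re z=0\}$. The same comparison shows that from then on they have laws comparable to that of a strand. This gives (c). \Cox

For an integer $T\ge1$, let $w_n$ be the $\PP^*$-probability that $Q(-T,0)$ is blocked and the $n$ slabs immediately to its left are crowded.

\begin{lem}\label{crit}
There is an $\eps_0=\eps_0(b_1)>0$ such that $b$ is permeable if, for some $T$,
\begin{equation}\label{c1}
\sum_{n\ge0}e^{T+n}w_n\le\eps_0 .
\end{equation}
Given $b_0>0$, there is an $\eps_1=\eps_1(b_0,b_1)>0$ such that $b\ge b_0$ is permeable if, for some $T$,
\begin{equation}\label{c2}
\sum_{i\ge1}e^{-i}a_b(T-i)\le\eps_1 .
\end{equation}
\end{lem}

\pf Let $q^*(t)$ be the $\PP^*$-probability that $Q(-t,0)$ is blocked, with $q^*=1$ for $t\le0$. Decompose according to the first uncrowded slab to the left of $-T$. By Lemma \ref{decouple}(b),
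\[
q^*(t)\le C\sum_{n\ge0}w_n\,q^*(t-T-n-1)\qquad(t>T).
\]
Take $\eps_0=1/(2eC)$. Since $w_n\le Ce^{-3n}$, condition (\ref{c1}) gives a $\gamma\in(1,2)$ with $C\sum_n w_ne^{\gamma(T+n+1)}\le1$. By induction $q^*(t)\le e^{\gamma(T-t)}$. One more use of Lemma \ref{decouple}(a) and (b) shows that $q_b(t)=O(e^{-\gamma t})$.

Return to the disk. For $x\in\partial\D$ let $\psi_x(z)=i(x-z)/(x+z)$. The region $\{r<|\psi_x|<r_0\}$ is conformally $Q(0,\log(r_0/r))$, so for fixed small $r_0$ it is blocked with probability $O(r^\gamma)$. Choose $O(1/r)$ points $x$ so that the sets $\{|\psi_x|<r\}$ cover a neighborhood of $\partial\D$ in $\D$. With probability tending to 1 as $r\to0$, none of these regions is blocked. In each of them take a passable arc whose ends are extremely close to the two boundary sides. The union of these arcs separates $\{|z|\le1-3r_0\}$ from a circle near $\partial\D$. It therefore contains a Jordan curve around this disk, and that curve is passable. So $b$ is permeable.

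Now let $b\ge b_0$. By Lemma \ref{decouple}(c), we may estimate $w_n$ under $\PP$. Let $i\ge0$ be the number of consecutive crowded slabs immediately to the right of $-T$. The mirror images of (b) and (c), together with (a), give
\[
w_n\le C\sum_{i\ge0}e^{-3(n+i)}q_b(T-i-1).
\]
Thus (\ref{c2}) implies (\ref{c1}) when $\eps_1$ is small. \Cox

\begin{lem}\label{base}
Some $b_0>0$ is permeable.
\end{lem}

\pf Take $b_1=1$ and consider first the $k$ strands alone. A {\em clean cut} is a cross-cut of $Q(-T,0)$, from the bottom to the top, that is passable for the strands and has its endpoints off them. Let $v_n$ be the probability that there is no clean cut and the strands crowd the $n$ slabs to the left of $-T$. A strand reaches $\{\re z=-t\}$ with probability of order $e^{-t}$. So the proof of Lemma \ref{decouple}(a) gives $v_n\le Ce^{-T-3n}$. We claim that $v_0=o(e^{-T})$.

If there is no clean cut, some strand reaches $\{\re z=1-T\}$. The probability that a second one also reaches $\{\re z=-T/2\}$ is $O(e^{-3T/2})$, so assume none does. Condition the first strand to go this far. Whenever it first reaches a line $\{\re z=-j\}$ with $T/2\le j\le3T/4$, it has conditional probability at least $c$ to do the following:
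\begin{quote}
1. move to the middle of the strip and first reach $\{\re z=-j-2\}$ there;

2. make a leftward run with a neck, as in Lemma \ref{exist}(a);

3. stay in $\{\re z<-j-2.9\}$ afterwards.
\end{quote}
The distance it advances before a trial is seen to fail has an exponential tail. So some trial succeeds with probability tending to 1.

After a success, the only piece of a strand in $Q(-j-2.8,-j-2.2)$ is part of the run. Its union with the two vertical sides is a locally connected continuum, in which the neck point separates the sides. That point is therefore on the boundary of both the upper and the lower complementary component, and is accessible from both. This gives a clean cut and proves the claim.

Hence we can fix $T$ with $\sum_ne^{T+n}v_n<\eps_0/2$. Now add the cloud and let $b\to0$. With probability tending to 1, it crosses none of a given finite set of slabs. It is contained in a copy of $A_b$. So by Lemma \ref{thin}, with probability tending to 1 a clean cut can be altered near its two ends so as to avoid the cloud as well. Thus $\limsup_{b\to0}w_n\le v_n$. As $w_n\le Ce^{-3n}$, condition (\ref{c1}) holds for small $b$. \Cox

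\begin{lem}\label{raise}
For each integer $t$ there are numbers $\eps(t,\delta)$, tending to 0 with $\delta$, such that $q_{h+\delta}(t)\le q_h(t-2)+\eps(t,\delta)$ for every permeable $h$.
\end{lem}

\pf Assume $t\ge3$, and carry the rectangles to the disk. Let $K$ be the cloud with profile $h+\delta$, and apply Lemma \ref{markov} at level $h$. The set $A$ has the law of $A_\delta$, whatever $h$ is. Work on the event of Lemma \ref{thin}, with $\eps$ small in terms of $t$. Then $\Xi'=\Phi^{-1}(\Xi)$ is, given $A$, a cloud with profile $h$ in $\D$. There are points $x_-$ and $x_+$ on the bottom and top of $Q(1,t-1)$ with $\Phi(x_\pm)\in\partial\D$.

Suppose $\Xi'$ does not block $Q(1,t-1)$. Since $h$ is permeable, $\Xi'$ has a passable Jordan curve as close to $\partial\D$ as we like. This curve contains two arcs that cross $Q(1/2,t-1/2)$ lengthwise, one passing near $x_-$ and the other near $x_+$. A passable arc across $Q(1,t-1)$ whose ends are still closer to $\partial\D$ meets both. So passable arcs in $Q(1/2,t-1/2)$ join arbitrarily small neighborhoods of $x_-$ and $x_+$. Their images under $\Phi$ lie in $Q(0,t)$ and are passable for $K$. Hence $K$ does not block $Q(0,t)$. \Cox

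The remaining ingredient is the next lemma, which is proved in Section 5.

\begin{lem}\label{gain}
Uniformly over permeable $h\in[b_0,b_1]$,
\[
\frac1T\sum_{t=1}^Ta_h(t)\to0\qquad\mbox{as }T\to\infty .
\]
\end{lem}

\noindent{\sc Proof of Theorem \ref{cuts}:} Let $b_0$ be as in Lemma \ref{base}, and let $b_1$ be arbitrarily large. By Lemma \ref{gain} and averaging over $T$, there is a $T_0$ with this property: for each permeable $h\in[b_0,b_1]$, some $T\le T_0$ satisfies
\[
e^2\sum_{i\ge1}e^{-i}a_h(T-2-i)\le\eps_1/2 .
\]
By Lemma \ref{raise}, there is a $\delta\in(0,1)$, not depending on $h$, for which $h+\delta$ satisfies (\ref{c2}). Finitely many steps take us from $b_0$ past $b_1$. So every $b$ is permeable.

Fix $z\in\D$ and $\eps>0$. An excursion can make a small loop around $z$. So by Property 3 there are $\rho,p>0$ such that, with probability $p$, the hole of $A_1$ containing $z$ contains the closed disk $\overline D(z,\rho)$ and lies in $D(z,\eps)$. Apply Lemma \ref{markov} with $f=h+1$. For every $h$, with probability at least $p$, the cloud with profile $h+1$ has a passable Jordan curve in $D(z,\eps)$ around $\overline D(z,\rho)$.

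Let $m$ be the $\nu$-measure of the set of single excursions that have no such curve. Then $p\le e^{-(h+1)^2m}$ for all $h$, so $m=0$. By compactness, for $\nu$-almost every excursion, any compact subset of $\D$ is covered by the interiors of finitely many passable Jordan curves of diameter at most $2\eps$. After it first hits $\{|z|=1/2\}$, an excursion is a Brownian motion. By scaling and translation, the same conclusion holds for $B$ on any bounded time interval, and we take one containing $[0,1]$ in its interior. \Cox

\section{The gain from the loops}

\noindent{\sc Proof of Lemma \ref{gain}:} We use half-plane coordinates, and write $D_r$ for the half-disk of radius $r$ about 0. Let $K$ be the Brownian cloud with profile $h$, and $K_N$ its lattice approximation. Let $\sigma$ be the supremum of the integers $t\ge0$ for which $K$ blocks $\{1<|z|<e^t\}$, with $\sigma=0$ if there are none. Then $q_h(t)=\PP(\sigma\ge t)$.

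Put $I=[-2,2]$ and $I'=\{|x|\ge e^T\}$. On the metric graph, take the loop soup and enlarge $K_N$ to the cloud with profile $2b_1$ on $I\cup I'$ and $h$ elsewhere. By Property 2,
\begin{equation}\label{upper}
\PP(\mbox{a high path joins $I$ to $I'$})\le Ce^{-T}.
\end{equation}
We will build such paths in a different way for each value of $\sigma$. All constants are uniform in $h$.

\medskip
\noindent{\bf 1. An obstacle forces a high path.} Let $\C$ be the union of the high paths from $I$ when the profile is raised on $I$ only. The added excursions with both ends in $I$ form a cloud with profile $(4b_1^2-h^2)^{1/2}\mathbf 1_I$, which exceeds $\frac32b_1\mathbf 1_I$. Let $R$ be the event that they and the loops contain a high path from $I$ to $I$ close to the semicircle $\{|z|=3/2\}$. This event is independent of $K$, and $\PP(R)\ge c$ by Lemma \ref{arch}(b). We claim that for $t\ge3$,
\begin{equation}\label{force}
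\PP(\sigma\ge t,\ R,\ \C\subset D_{e^t/2})\to0\qquad(N\to\infty).
\end{equation}
Pass to a subsequential limit of $K$, the first passage set $A$, and the indicator of $R\cap\{\C\subset D_{e^t/2}\}$. On this event, the unbounded hole of $A$ contains the semicircle $\{|z|=0.9e^t\}$ and misses $\overline{D_1}$. By Lemma \ref{markov}, the hole has passable Jordan curves surrounding any compact part of that semicircle. Such a curve contains an arc, on the inner side of the semicircle, that joins its two uncovered ends. So $\{1<|z|<e^t\}$ is not blocked, which proves (\ref{force}).

By Lemma \ref{arch}(c), $\C$ leaves $D_{e^t/2}$ with probability at most $Ce^{-t}$. With (\ref{force}) this gives
\begin{equation}\label{bounded}
a_h(t)\le C\quad\mbox{for all }t .
\end{equation}
Fix a small $\eta>0$, and let $\Gamma_t$ be the semicircle $\{|z|=e^t/2\}$ with the disks of radius $\eta e^t$ about its endpoints removed. By Lemma \ref{arch}(c) again, $\C$ meets those disks with probability at most $C\eta e^{-t}$. Hence the event $M_t$ that $\C$ meets $\Gamma_t$ satisfies
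\begin{equation}\label{inner}
\PP(\sigma=t,\ M_t)\ge c\,\PP(\sigma=t)-C\eta e^{-t}.
\end{equation}

\noindent{\bf 2. A high path from the outside.} Let $3\le t\le T-5$ and $r=e^{t+2}$, and let $\Omega$ be the half-plane minus $\overline{D_r}$. The loops and excursions contained in $\Omega$ give the free field in $\Omega$ with boundary values $2b_1$ on $I'$, $h$ on the rest of the real line, and 0 on the semicircle.

Replace the value 0 by $\theta$, and let $p(\theta)$ be the probability that a path in $\{\varphi>h\}$ joins $I'$ to $\{|z|=4r\}$. Property 2 gives $p(2b_1)\ge ce^{t-T}$, and Lemma \ref{arch}(c) gives $p(4b_1)\le Ce^{t-T}$. This event depends only on the field in $\{|z|\ge4r\}$. There, changing $\theta$ by $2b_1$ adds a function that can be extended so as to vanish on $\partial\Omega$ and have bounded energy. So by (\ref{cm}),
\[
p(0)\ge c\,p(2b_1)^2/p(4b_1)\ge ce^{t-T}.
\]
By Lemma \ref{arch}(c), a high path from $I'$ comes within $\eta_0r$ of $\pm4r$ with probability at most $C\eta_0e^{t-T}$. Fix $\eta_0$ small, and let $\Gamma_t'$ be the semicircle $\{|z|=4r\}$ with those two disks removed. Let $G_t$ be the event that the loops and excursions in $\Omega$ contain a high path from $I'$ to $\Gamma_t'$. Then
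\begin{equation}\label{outer}
\PP(G_t)\ge ce^{t-T}.
\end{equation}

\noindent{\bf 3. Summing over scales.} Let $L_t$ be the event that the loop soup alone contains a high circuit around $\Gamma_t\cup\Gamma_t'$. By Lemma \ref{arch}(a), $\PP(L_t)\ge c(\eta)$. On $M_t\cap G_t\cap L_t$, both high paths cross this circuit, so $I$ is joined to $I'$.

The event $\{\sigma=t\}$ is determined by the excursions of $K$ that meet $D_{e^{t+1}}$. So it agrees, up to probability $o(1)$ as $N\to\infty$, with an event determined by the excursions of $K_N$ that meet $\overline{D_r}$. Condition on these excursions. The events $M_t$, $G_t$ and $L_t$ are increasing in the remaining Poisson process, and the last two do not involve the conditioned excursions. By the FKG inequality, (\ref{inner}) and (\ref{outer}),
\[
\PP(\sigma=t,\ M_t,\ G_t,\ L_t)\ge c(\eta)\,e^{t-T}\big(c\,\PP(\sigma=t)-C\eta e^{-t}\big).
\]
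These events are disjoint for different $t$. Comparing with (\ref{upper}) yields
\[
\sum_{t=3}^{T-5}e^t\,\PP(\sigma=t)\le C(\eta)+C\eta T .
\]
By (\ref{bounded}), $\sigma$ is finite and $e^u\PP(\sigma=u)\le C$ for all $u$. Since $a_h(t)=\sum_{u\ge t}e^{t-u}e^u\PP(\sigma=u)$, we obtain $\sum_{t=1}^Ta_h(t)\le C(\eta)+C\eta T$. As $\eta$ is arbitrary, the lemma follows. \Cox

\section{The outer boundary: Proof of Theorem 1.1}

We use the standard duality of the square lattice: a finite nearest-neighbor component of the complement of a finite set is enclosed by a single cluster of that set.

\medskip
\noindent{\sc Proof of} (ii): Every subsequence has a further subsequence along which, almost surely, the events $E\cap H_n$ of Lemma \ref{stable} eventually fail for all rational $s,s'$ and all $W$ with rational endpoints. We work along it.

Let $\Gamma$ be one of the curves in Theorem \ref{cuts}, and let $t_1<\dots<t_m$ be the times in $[0,1]$ at which $B$ is on $\Gamma$. Each $t_i$ is a neck. So there are rationals $s_i<t_i<s_i'$ and gaps $k_i$ of $[s_in,s_i'n]$ with $k_i/n\to t_i$. The $k_i$ divide the walk into stretches. Color each stretch by the side of $\Gamma$ on which $B$ lies during the corresponding time interval. (A stretch at either end whose limiting duration is zero gets the color of its neighbor.)

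For large $n$, sites from stretches of different colors are neither equal nor adjacent. Otherwise, along a subsequence, their rescaled times would converge to times $t,t'$ with $B(t)=B(t')$. If this point is not on $\Gamma$, the two colors eventually agree. If it is on $\Gamma$, then $t=t'=t_i$ for some $i$, since the point is visited once. The two times then lie in $[s_in,s_i'n]$ on opposite sides of the gap $k_i$, which is impossible.

Thus each cluster has a single color. For large $n$, every rescaled site lies inside one of the finitely many curves $\Gamma$, at a distance from it that is bounded below. Its cluster then has the inside color for that curve, and so has rescaled diameter at most $\eps+o(1)$. \Cox

\noindent{\sc Proof of} (iii): Let $x$ be a visited site. Among the clusters that contain or enclose $x$, take one that reaches farthest to the right in the original lattice. The right neighbor of its rightmost site is unvisited and is not enclosed by any cluster. So that site lies in $\partial S[0,n]$. By (ii), every visited site is within $o(\sqrt n)$ of the outer boundary, and Donsker's theorem gives the result. \Cox

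\noindent{\sc Proof of} (i): The upper bound is trivial. Fix $\eta\in(0,1)$. Let $U_n$ be the event that $|S(j)-10j/\sqrt n|<\sqrt n/2$ for all $j\le n$, and let $2c_0=\lim\PP(U_n)>0$. Take $\kappa<c_0/20$, then $M$ large, and then $L$ large.

For an interval $J=[a,a+\ell]$, let $Y(J)$ be the number of sites of $\partial S[J]$ within distance $\sqrt\ell$ of $S(a)+5\sqrt\ell$. Call $J$ {\bf rich} if
\[
|S(a+\ell)-S(a)-10\sqrt\ell\,|<\sqrt\ell\qquad\mbox{and}\qquad Y(J)\ge(\ell/L)^{1-\eta}.
\]
Call $J$ {\bf $W$-isolated} if the walk stays more than $3\sqrt\ell$ away from $S(a)+5\sqrt\ell$ during the $W\ell$ steps before $J$, and more than $3\sqrt\ell$ away from $S(a+\ell)-5\sqrt\ell$ during the $W\ell$ steps after $J$. These two properties are independent. As $\ell\to\infty$, the probability of $W$-isolation tends to a number $p_W$, and $p_W\sim C/\log^2W$ by Spitzer (1958).

We show by induction that $[0,n]$ is rich with probability at least $c_0$ for all $n\ge L/(2M)$. If $n\le L$, then $U_n$ implies richness. Indeed, the disk in the definition of $Y$ contains both visited sites and sites of the infinite complementary component, so $Y\ge1$.

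Now let $n>L$ and $\ell=\lfloor n/M\rfloor$, and consider $J_i=[i\ell,(i+1)\ell]$ for $|i-M/2|\le M/100$. Put $W=\lceil M^{1-\kappa}\rceil$, and let $X$ be the number of $J_i$ that are rich and $W$-isolated. By the induction hypothesis, $\E X\ge c\,M/\log^2M$. Indices differing by more than $2W+1$ give independent events, so the variance of $X$ is at most $(4W+3)\E X$. Hence $X\ge\E X/2$ with probability at least $1-\kappa$.

Since $p_M/p_W\to(1-\kappa)^2$, the expected number of these intervals that are not $M$-isolated is at most $3\kappa\,\E X$. So with probability at least $1-13\kappa$, at least $\E X/4\ge2M^{1-\eta}$ of the $J_i$ are rich and $M$-isolated. By (ii), with probability at least $1-\kappa$, all clusters of $S[0,n]$ have diameter less than $\sqrt\ell/2$. Assume that both events occur.

Let $J_i$ be rich and $M$-isolated. Within distance $2\sqrt\ell$ of $S(i\ell)+5\sqrt\ell$, the walk on $[0,n]$ makes visits only during $J_i$. Let $x$ be counted by $Y(J_i)$, and let $y$ be its neighbor in the infinite component of the complement of $S[J_i]$. Then $y\notin S[0,n]$. A cluster of $S[0,n]$ enclosing $y$ would be small enough to lie in $S[J_i]$, which is impossible. So $x\in\partial S[0,n]$. Different $i$ give different sites, again by isolation. We have therefore found at least
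\[
2M^{1-\eta}(\ell/L)^{1-\eta}\ge(n/L)^{1-\eta}
\]
sites of $\partial S[0,n]$, with probability at least $1-14\kappa$.

On $U_n$ all these sites are within $\sqrt n$ of $5\sqrt n$. So $[0,n]$ is rich with probability at least $\PP(U_n)-14\kappa\ge c_0$, which completes the induction. The same estimate shows that $|\partial S[0,n]|\ge(n/L)^{1-\eta}$ with probability at least $1-14\kappa$ for all $n>L$. As $\kappa$ and $\eta$ are arbitrarily small, (i) follows. \Cox

\noindent{\sc Proof of} (iv): The probability $d(m)=\PP(0\in\partial S[0,m])$ is nonincreasing in $m$. If $S(j)\in\partial S[0,n]$, then $S(j)\in\partial S[j,n]$. So by (i),
\[
\sum_{m=0}^nd(m)\ge\E|\partial S[0,n]|\ge n^{1-o(1)}.
\]
If $d(m)\le m^{-\eps}$ for arbitrarily large $m$, then for $n=\lfloor m^{1+\eps}\rfloor$ the left side is at most $2m+1$. This is a contradiction. \Cox

\section{Concluding remarks}

The ability to jump was used only once, to check that $p(n)>0$ in Lemma \ref{exist}. So the same proof gives (ii) when sites are called adjacent up to any fixed distance $r$, provided that some possible step is longer than $r$. For a walk with unbounded steps, no fixed thickening of the range restores a macroscopic cluster. Joining consecutive positions by segments is a different matter, since it closes every gap.

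We have not determined the factor $n^{-o(1)}$ in Theorem \ref{main}(i), and our argument gives no rate. This factor cannot be a constant, since the whole range has only $o(n)$ sites. It would be interesting to know whether the outer boundary has order $n/(\log n)^\beta$ for some $\beta$ that is the same for all irreducible walks covered by the theorem.

\section*{References}
\begin{description}\small\itemsep0pt
\item A\"\i d\'ekon, E. (2020). Cluster explorations of the loop soup on a metric graph related to the Gaussian free field. arXiv:2009.05120.
\item Aru, J., Lupu, T. and Sep\'ulveda, A. (2020a). First passage sets of the 2D continuum Gaussian free field. {\em Probab. Theory Related Fields} {\bf 176}.
\item Aru, J., Lupu, T. and Sep\'ulveda, A. (2020b). The first passage sets of the 2D Gaussian free field: convergence and isomorphisms. {\em Comm. Math. Phys.} {\bf 375}; arXiv:1805.09204.
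\item Aru, J. and Sep\'ulveda, A. (2018). Two-valued local sets of the 2D continuum Gaussian free field: connectivity, labels, and induced metrics. {\em Electron. J. Probab.} {\bf 23}; arXiv:1801.03828.
\item Bishop, C. J., Jones, P. W., Pemantle, R. and Peres, Y. (1997). The dimension of the Brownian frontier is greater than 1. {\em J. Funct. Anal.} {\bf 143}, 309--336.
\item Burdzy, K. (1989). Cut points on Brownian paths. {\em Ann. Probab.} {\bf 17}.
\item Cranston, M. and Mountford, T. (1991). An extension of a result of Burdzy and Lawler. {\em Probab. Theory Related Fields} {\bf 89}.
\item Desbois, J. and Ouvry, S. (2008). Numerical studies of planar closed random walks. arXiv:0804.1002.
\item Grossman, T. and Aharony, A. (1987). Accessible external perimeters of percolation clusters. {\em J. Phys. A} {\bf 20}.
\item Gwynne, E. and Pfeffer, J. (2020). Connectivity properties of the adjacency graph of SLE$_\kappa$ bubbles for $\kappa\in(4,8)$. {\em Ann. Probab.} {\bf 48}.
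\item Lawler, G. F. (1996). The dimension of the frontier of planar Brownian motion. {\em Electron. Comm. Probab.} {\bf 1}, 29--47.
\item Lawler, G. F. and Puckette, E. E. (1997). The disconnection exponent for simple random walk. {\em Israel J. Math.} {\bf 99}.
\item Lawler, G. F. and Puckette, E. E. (2000). The intersection exponent for simple random walk. {\em Combin. Probab. Comput.} {\bf 9}.
\item Lawler, G. F., Schramm, O. and Werner, W. (2001). The dimension of the planar Brownian frontier is 4/3. {\em Math. Res. Lett.} {\bf 8}.
\item Le Jan, Y. (2011). {\em Markov Paths, Loops and Fields}. Lecture Notes in Math. 2026, Springer.
\item Lupu, T. (2016). From loop clusters and random interlacements to the free field. {\em Ann. Probab.} {\bf 44}.
\item Lupu, T. and Werner, W. (2018). The random pseudo-metric on a graph defined via the zero-set of the Gaussian free field on its metric graph. {\em Probab. Theory Related Fields} {\bf 171}; arXiv:1607.06424.
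\item Mandelbrot, B. B. (1982). {\em The Fractal Geometry of Nature}. Freeman.
\item M\"orters, P. and Peres, Y. (2010). {\em Brownian Motion}. Cambridge University Press.
\item Pommerenke, Ch. (1992). {\em Boundary Behaviour of Conformal Maps}. Springer.
\item Spitzer, F. (1958). Some theorems concerning 2-dimensional Brownian motion. {\em Trans. Amer. Math. Soc.} {\bf 87}.
\item Werner, W. (2016). On the spatial Markov property of soups of unoriented and oriented loops. {\em S\'eminaire de Probabilit\'es} {\bf XLVIII}; arXiv:1508.03696.
\end{description}

\end{document}
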